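\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\N{{\mathcal N}}
\def\O{{\mathcal O}}
\def\K{{\mathcal K}}
\def\L{{\mathcal L}}
\def\I{{\mathcal I}}
\def\J{{\mathcal J}}
\def\C{{\mathcal C}}
\def\T{{\mathcal T}}
\def\m{{\mathfrak m}}
\def\*{\otimes}
\def\wt{\operatorname{wt}}

\begin{document}

\title[Isolated curves in every Calabi-Yau threefold]{Isolated smooth curves of prescribed degree and genus in every Calabi-Yau threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a criterion for an inseparable map from a nodal curve to a $K$-trivial threefold in characteristic $p$ to lift to a smooth isolated curve in characteristic zero. We deduce that every Calabi-Yau threefold contains smooth isolated curves of degree $d$ and genus $g$ whenever $d$ is large, $d$ is the degree of a homology class, and $d^{\varepsilon}\le g\le\kappa d^{3/2}$. Here $\varepsilon>0$ is arbitrary and $\kappa>0$ depends only on the polarized threefold. The exponent $3/2$ is optimal.
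\end{abstract}

\maketitle

\section{Introduction}

A smooth curve $C$ in a smooth projective threefold $Y$ is \emph{isolated} if $H^0(\N_{C/Y})=0$. On a Calabi-Yau threefold one always has $\chi(\N_{C/Y})=0$, so isolated curves ought to be plentiful. The curves that are easy to write down, however, move in large families. We ask for which degrees and genera isolated curves exist.

Earlier work concentrates on the general member of the five families of Calabi-Yau complete intersection ($CICY$) threefolds. Isolated rational curves were found in \cite{cl,katz,og,EJS}. Continuing work of Kley \cite{kl}, Knutsen \cite[Thm.~1.1]{kn} gave conditions under which a linear system on a surface in a nodal threefold leaves isolated curves on a smoothing. He obtained such curves in all large degrees for $g\le 22,15,7,10,3$ on the general $CICY$ of type $(5)$, $(4,2)$, $(3,3)$, $(3,2,2)$, $(2,2,2,2)$ respectively \cite[Thm.~1.2]{kn}. Yu \cite{yu1} added finitely many cases with $g\le 29$. Zahariuc \cite{za} constructed rigid stable maps of every genus to the general quintic. Ran \cite{ran} obtained smooth isolated curves for $g\ge1$ and $d\ge 24g+25$ on the general $CICY$ of type $(5)$ or $(4,2)$.

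These proofs all degenerate the threefold, so they give no information on a prescribed one. Here we keep the threefold fixed and reduce it modulo a prime. We have two aims:
\begin{itemize}
\item to give a criterion for a map built from Frobenius morphisms to lift to a smooth isolated curve, see Theorem \ref{criterion};
\item to extend Knutsen's existence theorem from general complete intersections to all Calabi-Yau threefolds, in a range of genera that reaches the largest possible order of magnitude, see Theorem \ref{main}.
\end{itemize}

\medskip
{\bf Setting and assumptions.}
Let $k$ be algebraically closed of characteristic $p\ge5$, let $W=W(k)$ and $W_2=W/p^2$. Consider a smooth projective threefold over $W$ with a nowhere vanishing $3$-form $\Omega$ and special fibre $Y_0$. Let $X\cup C\subset Y_0$ be a connected nodal curve with smooth components, where $C$ is a disjoint union of curves of genus at least two. We call the points of $P=X\cap C$ \emph{contacts}. Let $F:C'\to C$ be, on each component, a positive iterate of the $k$-linear Frobenius morphism. Gluing along $P$ gives a stable map
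\[ f_0:\Sigma=X\cup_P C'\longrightarrow Y_0 . \]

Put $E=F^*(\T_{Y_0}|_C)$. At each contact $x$, fix a tangent vector $e_x\neq0$ of $X$, a coordinate $u$ on $C'$, and a frame of $E$ pulled back from $C$. Let $E^+\supset E$ be the sheaf of sections that are regular off $P$ and have the form
\[ \sigma=t\,e_x/u+\sigma_0+O(u),\qquad t\in k, \]
at each contact. Let $a_x(\sigma)$ be the class of $\sigma_0$ in the line $T_xY_0/(T_xC+ke_x)$, and set $\K=F_*E^+/\T_C$. We assume:
\begin{itemize}
\item[(A1)] $X$ is isostatic (see Section \ref{sec:nodal}) and its components lift to $W_2$;
\item[(A2)] the map $a=(a_x):H^0(\K)\to k^P$ is injective.
\end{itemize}
Let $\Phi$ be the space of $\varphi\in H^0(E\*\omega_{C'}(2P))$ that have the form
\[ \varphi=\big(-t_xe_x/u^2+w_x+O(u)\big)\,du \]
at each contact. For $\varphi\in\Phi$ we consider the conditions:
\begin{itemize}
\item[(A3)] the image of $\varphi$ in $F^*\N_C\*\omega_{C'}(2P)$ vanishes nowhere;
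\item[(A4)] no nonzero $\eta\in H^0(E^\vee\*\omega_{C'}(P))$ satisfies $\langle\eta,\varphi\rangle=0$;
\item[(A5)] $\sum_{x\in P}t_x\,\Omega(e_x,w_x,s^z(x))\ne c_z$ for every node $z$ of $X$.
\end{itemize}
The normal vector fields $s^z$ and the constants $c_z$ depend only on $X$. They are defined in Section \ref{sec:nodal}.

\begin{theorem}\label{criterion}
Assume (A1) and (A2). Then $f_0$ lifts to a stable map $f$ over a discrete valuation ring that is finite and flat over $W$. For any such lift, $df$ is divisible by $p$ along $C'\setminus P$, and $df/p$ reduces to an element $\varphi\in\Phi$. If $\varphi$ satisfies (A3)--(A5), then the generic fibre of $f$ is the embedding of a smooth isolated curve.
\end{theorem}

The main result of the paper is the following application.

\begin{theorem}\label{main}
Let $Y$ be a Calabi-Yau threefold and $H$ an ample divisor on $Y$. There is a constant $\kappa>0$ such that, for every $\varepsilon>0$ and every $\beta\in H_2(Y,\ZZ)$, there is a $d_0$ with the following property. If $\gamma\in\beta+\ZZ H^2$ has degree $d=H\cdot\gamma\ge d_0$, and $g$ is an integer with
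\[ d^{\varepsilon}\le g\le\kappa\,d^{3/2}, \]
then $Y$ contains a smooth, connected, isolated curve of class $\gamma$ and genus $g$.
\end{theorem}

In particular, \emph{every} smooth $CICY$ threefold contains smooth isolated curves of every large degree $d$ and every genus in this range. Moreover, every Calabi-Yau threefold, rigid or not, contains smooth isolated curves of every sufficiently large genus.

Isolated curves on $Y$ always satisfy $g=O(d^{3/2})$, see Proposition \ref{upper}. So the upper bound is optimal up to the constant, and the limit points of $\log g/\log d$ over all isolated curves form exactly the interval $[0,3/2]$. The theorem does not reach fixed genus and unbounded degree, so it does not contain the results of \cite{kn,ran} on general threefolds. Some lower bound on $g$ is needed, since \'etale quotients of abelian threefolds contain no rational curves. We do not know whether a constant lower bound suffices.

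The paper has two parts. Sections \ref{sec:nodal} and \ref{sec:crit} prove Theorem \ref{criterion}. Raising degrees by Frobenius goes back to Mori \cite{mori}, and dividing $df$ by $p$ is familiar from \cite{DI}. Rigidifying a curve modulo $p$ in order to lift it is the method used for $K3$ surfaces in \cite{BHT,LL}.

Sections \ref{sec:ci}--\ref{sec:main} prove Theorem \ref{main} by counting complete intersection curves over a finite field. Lemma \ref{test} shows that their incidences can be neither deformed nor lifted modulo $p^2$. The first fact lets us build isostatic curves $X$. The second gives many choices of $X$ with the same contacts but different lifts, enough to put $\varphi$ in general position. Finally, the Frobenius components supply degree at little cost in genus, and a determinantal component supplies genus at little cost in degree.

\subsection*{Conventions and definitions}
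A Calabi-Yau threefold is a smooth complex projective threefold $Y$ with $\omega_Y\simeq\O_Y$ and $h^1(\O_Y)=0$. Then $h^2(\O_Y)=0$ and $H^0(\T_Y)=H^0(\Omega^2_Y)=0$. We write $\N_D$ for the normal bundle of a curve $D$ in the threefold. The \emph{weight} of a smooth, possibly disconnected, curve is $\wt(D)=h^0(\N_D)-\chi(\O_D)$.

\section{Nodal curves in $K$-trivial threefolds}\label{sec:nodal}

Let $B$ be $k[\varpi]/(\varpi^2)$ or $W_2$. The lifts to $B$ of a smooth curve $D\subset Y_0$, if there are any, form a torsor under $H^0(\N_D)$. The lifts of a point $x\in D$ form an affine space under $T_xY_0$. Those lying on a given lift of $D$ form a line parallel to $T_xD$.

Let $D$ and $D'$ cross at $x$ with distinct tangents. A lift of each gives two affine lines. Their difference is an element of $T_xY_0/(T_xD+T_xD')$, which we call the \emph{gap}. It vanishes exactly when the lifts share a point over $x$, and their union is then a trivial deformation of the node. Evaluation at $x$ modulo $T_xD'$ is a linear form on $H^0(\N_D)$, defined up to a scalar. We call it the \emph{form of $D'$ on $D$}.

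Let $X$ be a nodal curve with smooth components. At each node choose formal coordinates with $X=\{y_1y_2=y_3=0\}$, and measure gaps by $\Omega(\partial_1,\partial_2,\cdot)$. Taking gaps defines a linear map
\[ \rho_X:\bigoplus_{D\subset X}H^0(\N_D)\longrightarrow k^{\operatorname{Sing}X}. \]
Elements of its kernel are \emph{motions}. Borrowing a word from the theory of frameworks, we call $X$ \emph{isostatic} if $\rho_X$ is bijective. In that case $s^z$ denotes the element with gap $1$ at the node $z$ and gap $0$ at the other nodes. Counting nodes gives
\begin{equation}\label{genus}
p_a(X)-1=\sum_{D\subset X}\wt(D).
\end{equation}

\begin{lemma}\label{residue}
Let $X$ be isostatic.
\begin{itemize}
\item[(a)] Let $\nu$ be a section of $\N_X$ with simple poles at finitely many smooth points $x$. Write the polar part as $b_x/v$, where $v$ is a coordinate with $\partial_v=e_x$. If $\nu$ deforms the node $z$ to $y_1y_2=\tau_z\varpi$, then $\tau_z=-\sum_x\Omega(e_x,b_x,s^z(x))$.
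\item[(b)] $H^0(\N_X)=H^1(\N_X)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
On the two branches at a node $z'$, the polar parts of $\nu$ are $\tau_{z'}\partial_2/y_1$ and $\tau_{z'}\partial_1/y_2$. So the two residues at $z'$ of the $1$-form $\Omega(\cdot,\nu,s^z)$ add up to $\tau_{z'}\rho_X(s^z)_{z'}$. The residue theorem gives (a).

If $\nu$ has no poles, then all $\tau_z$ vanish. Thus $\nu$ is a motion, hence zero. As $\det\N_X\simeq\omega_X$, Serre duality gives $h^1(\N_X)=h^0(\N_X)$.
\end{proof}

An isostatic curve therefore has a unique lift $\widehat X$ to $W$, and each of its embedded deformations is induced by $\widehat X$. If its components lift to $W_2$, they do so in exactly one way with zero gaps, and this is $\widehat X$ modulo $p^2$. Hence at a node $z$ the curve $\widehat X$ has equations $y_3=0$, $y_1y_2\equiv p^2c_z$ modulo $p^3$. This defines $c_z\in k$.

We say that a smooth curve $D$ is \emph{pinned} to $X$ if $X\cup D$ is nodal and the forms on $D$ of the branches of $X$ are a basis of $H^0(\N_D)^\vee$. Then $\rho_{X\cup D}$ has the same kernel and cokernel as $\rho_X$. Any collection of normal vector fields on the components of $X$ extends uniquely to $D$ with zero gaps at the new nodes. We always extend in this way.

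\section{Proof of Theorem \ref{criterion}}\label{sec:crit}

Let $Q$ denote the degree of $F$ on the component under discussion, and $\nabla$ the canonical connection of $E$. Call a deformation of $f_0$ over an Artinian $k$-algebra $B$ \emph{inseparable} if:
\begin{itemize}
\item no node is smoothed, and the deformation is trivial on $X$ and its marked points $P$;
\item on $C'_B$ it is the relative Frobenius of degree $Q$, followed by an isomorphism onto $C\times\operatorname{Spec}B$.
\end{itemize}

We use local coordinates $y=(y_1,y_2,y_3)$ over $W$ in which $C$ is the $y_1$-axis modulo $p$. At a contact we also require that $X$ is the $y_2$-axis modulo $p$, with $e_x=\partial_2$. Let $f$ be a deformation over a complete local ring $B$ that is inseparable modulo an element $\varpi$ dividing $p$. At a contact its source is $B[[u,v]]/(uv-\varpi t)$, and for suitable $u,v$ we have
\begin{equation}\label{local}
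f^*y=\big(h(u^Q),\,v,\,0\big)+\varpi\big(\alpha(u)+\lambda(v)\big),\qquad h(0)=0,\quad\lambda(0)=0.
\end{equation}

\begin{lemma}\label{compare}
Let $(B,\m)$ be an Artinian local $W$-algebra with residue field $k$. Let $0\ne\varpi\in\m$ satisfy $\m\varpi=0$ and $p=c\varpi$. Let $X$ and $X'$ satisfy (A1), and suppose that they meet $C$ at the same contacts and along the same components. Let $f,f'$ be deformations over $B$ of the two stable maps, both inseparable modulo $\varpi$.

Then $df/\varpi$ and $df'/\varpi$ lie in $\Phi$, and there is a $\sigma\in H^0(\K)$ with
\[ df/\varpi-df'/\varpi=\nabla\sigma,\qquad a_x(\sigma)=c\,\delta_x. \]
Here $\delta_x$ is the value at $x$, modulo $T_xC$, of the difference between the lifts of $X$ and $X'$ to $W_2$. If $c=0$, $f'$ is trivial and $\sigma=0$, then $f$ is inseparable.
\end{lemma}

\begin{proof}
On $C'\setminus P$, let $\J$ be the sheaf of linear combinations of $Q$-th powers with coefficients in $\m$. Since $p\m=0$, its sections are series in $u^Q$ for every coordinate $u$.

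Identify the two sources locally. Then $f^*y_1-f'^*y_1\in\J+\varpi\O$, and the differences for $y_2,y_3$ lie in $\varpi\O$. The coefficients of $\varpi$ give a local section of $E$ whose first entry is defined up to a $Q$-th power. This is a local section $\sigma$ of $\K$.

A different identification changes $f'^*y_1$ by an element of $\J$ and fixes all multiples of $\varpi$. Under a change of the coordinates $y$, Taylor's formula shows that the terms in $\J$ contribute only terms in $\J$, and only to the first entry. The coefficients of $\varpi$ transform as a vector. So the local sections glue. Moreover $df$ and $df'$ are divisible by $\varpi$, and $d\J=0$ gives $df-df'=\varpi\nabla\sigma$.

At a contact we use \eqref{local}. On the branch of $C'$ we have $v=\varpi t/u$, so that
\[ f^*y=(h(u^Q),0,0)+\varpi\big(t\partial_2/u+\alpha(u)\big). \]
Hence $\sigma\in H^0(\K)$ and $df/\varpi\in\Phi$, with $t_x=t$ and $w_x=\frac{d\alpha}{du}(0)$ modulo $\m$.

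On the branch of $X$ we have $u=\varpi t/v$, so $f^*y=(0,v,0)+\varpi(\alpha(0)+\lambda(v))$ has no pole. Thus $f$ induces an embedded deformation of $X$. It must be the one induced by $\widehat X$, and it passes through the point $\varpi\alpha(0)$. Comparing with $f'$ gives $a_x(\sigma)=c\delta_x$.

In the situation of the last assertion we get $t=0$ at all contacts. On $C'_B$ we get $f^*y_2=f^*y_3=0$, while $f^*y_1$ is a function on the Frobenius twist. So $f$ is inseparable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
\emph{Existence.} By (A2), Lemma \ref{compare} and induction on the length, every deformation of $f_0$ over an Artinian $k$-algebra is inseparable. Along a formal arc in characteristic $p$, the Frobenius twist of the pointed curve $(C',P)$ is therefore constant. The base being reduced, $(C',P)$ is constant. As $C$ has no vector fields, so is the map.

Hence $f_0$ is an isolated point of the space of stable maps to $Y_0$. The space of stable maps over $W$ has dimension at least
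\[ 1+\chi(f_0^*\T_{Y_0})+3p_a(\Sigma)-3=1 \]
at $f_0$ (apply \cite[Thm.~II.1.7]{ko} over a versal deformation of $\Sigma$). This gives a lift $f:\mathcal S\to\mathcal Y$ over a ring $(O,\m)$ as required, where $\mathcal Y$ denotes the threefold over $O$. Any such lift is inseparable modulo $p$, and Lemma \ref{compare} with $B=O/p\m$ gives $\varphi\in\Phi$. Assume now (A3)--(A5).

\emph{Smoothness.} By (A3), the element $t$ in \eqref{local}, where $\varpi=p$, is a unit. So the contacts are smoothed. On the branch of $X$ we have $u=pt/v$. Modulo $p^2\m$, the only pole of $f^*y$ is then $p^2t_xw_x/v$. Thus, away from $C'$, the image of $f$ agrees with $\widehat X$ modulo $p^2$. At the next order it differs from $\widehat X$ by a section of $\N_X$ with polar parts $t_xw_x/v$. By Lemma \ref{residue}, the node $z$ is deformed to
\[ y_1y_2\equiv p^2\Big(c_z-\sum_xt_x\Omega(e_x,w_x,s^z(x))\Big)\mod p^2\m. \]
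By (A5) it is smoothed. The generic fibre of $\mathcal S$ is therefore smooth, and it is geometrically connected since $\Sigma$ is connected.

\emph{Embedding.} As $f_0$ is injective, it suffices to show that $f$ is injective and unramified on the set of points specializing to a given $x\in\Sigma$. This is clear if $x\notin C'$. If $x\in C'\setminus P$, then by (A3) one of the series $f^*y_2/p$, $f^*y_3/p$ has a unit as its derivative. If $x\in P$, then by \eqref{local} the difference quotient of $f^*y_2$ between points with coordinates $u,u'$ is
\[ -\frac{pt}{uu'}\cdot(\text{unit})+p\cdot(\text{integral element}). \]
This is nonzero because $u$ and $u'$ have positive valuation. The case $u=u'$ gives the derivative.

\emph{Isolation.} On the generic fibre $\N\simeq\N^\vee\*\omega$. A nonzero section gives a section $\eta$ of $f^*\Omega^1_{\mathcal Y/O}\*\omega_{\mathcal S/O}$ with nonzero reduction $\eta_0$. Its image in $\Omega^1_{\mathcal S/O}\*\omega_{\mathcal S/O}$ is zero, because that sheaf is flat over $O$.

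Dividing this relation by $p$ along $C'$ yields $\langle\eta_0,\varphi\rangle=0$. So $\eta_0$ vanishes on $C'$ by (A4). It then has no poles at the contacts, and it is a section of $\N_X^\vee\*\omega_X$. By Lemma \ref{residue}(b) it is zero, a contradiction.
\end{proof}

\section{Complete intersection curves over finite fields}\label{sec:ci}

Fix $Y,H,\beta$ and $0<\varepsilon\le1/2$. Let $L=\O_Y(1)$ be a very ample multiple of $H$. Then $H^1(\O_Y(t))=H^2(\O_Y(t))=0$ for all $t$. A curve of \emph{type} $(a,b)$ is a smooth complete intersection $D$ of members of $|aL|$ and $|bL|$. By the Koszul complex, these curves form a smooth family with tangent space $H^0(\N_D)$.

We fix two types, each with $a$ large and $b$ large compared with $a$. Specifically, we require that $a\ge10$, that $b\ge h^0(\O_Y(a))$, that Lemma \ref{strong} applies, and that $h^0(\N_D)>8(A+1)/\varepsilon$, where $A$ is the absolute constant introduced below. Let the two types have classes $j_iH^2$ and weights $\wt_i$, for $i=1,2$. Taking the second type much larger than the first, we have
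\[ I:=|j_1\wt_2-j_2\wt_1|\ne0 . \]

For each residue class modulo $I$ we also fix a smooth, possibly disconnected, \emph{correction curve} of class $\beta+j'H^2$, with $j'$ in that residue class. These exist. Indeed, every class in $H_2(Y,\ZZ)$ is algebraic \cite{vo}, and so is an integral combination of smooth curves \cite{hi}. The residual of a smooth curve in a general complete intersection of high degrees divisible by $I$ is smooth and has the opposite class modulo $IH^2$. It also avoids any given curve that shares no component with the original. Passing to the residual once or twice for each summand gives the required curve.

Spread these data out over a smooth $\ZZ$-algebra $R\subset\CC$, keeping the vanishing statements on all fibres. We may assume that $R$ is \'etale over a polynomial ring. It has a point over a number field, so by Chebotarev's theorem, for large $d$ there is a prime
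\[ d^{\varepsilon/4}\le p\le 2d^{\varepsilon/4} \]
with a homomorphism $R\to\FF_p$. Lifting the \'etale coordinates to algebraically independent elements gives an embedding $R\subset\ZZ_p$. Choose a power $q$ of $p$ with $d^A\le q\le d^{A+1}$. Put $\FF=\FF_q$ and $k=\overline\FF$, and let $Y_0$ be the reduction of $Y$ over $\FF$.

All asymptotic notation refers to $d\to\infty$, and ``almost all'' means a proportion $1-o(1)$. We write $O^*(x)$ for $O(d^cx)$ with $c$ an absolute constant. Only finitely many such estimates occur. We take $A$ so large that each $O^*(1)$ is $O(q^{1/100})$.

Let $M_1,M_2$ be the sets of curves of the two types over $\FF$. The letter $M$ denotes either set, with type $(a,b)$ and dimension $n=h^0(\N_D)$. Two curves are \emph{adjacent} if their intersection is one reduced point. In the next lemma, curves are smooth, geometrically connected, defined over $\FF$, and of degree $O(d)$.

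\begin{lemma}\label{count}
Let $\C$ be a set of at most two disjoint curves. Let $M(\C)$ be the set of members of $M$ adjacent to each of them, and let $D$ be uniformly distributed in $M(\C)$.
\begin{itemize}
\item[(a)] $\#M(\C)=(1+o(1))q^{n-\#\C}$.
\item[(b)] $D$ meets a member $G$ of $\C$ at a given point, with a given tangent direction, with probability $O(q^{-3})$. The form of $D$ on $G$ kills a given nonzero section of $\N_G$ with probability $O^*(q^{-1})$.
\item[(c)] $D$ meets a given curve not in $\C$ with probability $O^*(q^{-1})$.
\item[(d)] For distinct $G,G'\in M_1\cup M_2$, there are $O(q^{n-1})$ members of $M$ meeting $G$, and $O(q^{n-2})$ meeting both.
\item[(e)] If $\#\C=1$ and $D'$ is uniform in $M_i(\{D\})$, then the law of $D'$ differs from the uniform law on $M_i$ by $o(1)$ in total variation.
\end{itemize}
\end{lemma}

\begin{proof}
Each member of $M$ is cut out by the same number of pairs of equations. As $a\ge10$, a subscheme of length $l\le10$ imposes $2l$ independent linear conditions on these pairs. Hence meeting one curve is one condition, meeting two is two conditions, and meeting three without a common point is three. Meeting a member of $\C$ in a scheme of length at least two costs a further condition. The same count shows that a general pair through at most two given points defines a smooth curve.

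By B\'ezout's theorem all these loci have degree $O^*(1)$, and degree $O(1)$ in case (d). An affine variety of dimension $l$ and degree $\delta$ has at most $\delta q^l$ rational points, and each of our curves has $(1+o(1))q$ by Weil's estimate. Summing over the points of intersection gives (a), (c), (d) and the first part of (b). The second part follows, since a nonzero section of $\N_G$ has $O^*(1)$ zeros. Finally, (e) follows from (c) and from (a) applied to $\C\cup\{D'\}$.
\end{proof}

The next proof adapts arguments of Flenner \cite{fl} and Langer \cite{la}.

\begin{lemma}\label{strong}
Assume that $a$ is large and that $b$ is large compared with $a$. Let $Q\le d$ be a power of $p$, and let $F$ have degree $Q$. Then $h^0(F^*(\T_{Y_0}|_C))\le3$ for almost all $C\in M$.
\end{lemma}

\begin{proof}
We use two results of \cite{fl} in characteristic zero. The kernel $S_\nu$ of $H^0(\O_{\PP^3}(\nu))\*\O\to\O(\nu)$ is semistable, and a semistable bundle stays semistable on a general hypersurface of large degree. Also, $\T_Y$ is semistable by Yau's theorem.

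Choose finite linear projections $\pi_1,\pi_2:Y\to\PP^3$ that together map $Y$ birationally onto its image. Fix $\nu$ such that the semistable bundles $\pi_i^*S_\nu$ have $L$-slope greater than $-1/2$. Let $V_t$ be the kernel of $H^0(\O_Y(t))\*\O_Y\to\O_Y(t)$. The fibres of the two bundles $\pi_i^*S_\nu$ at a general point generate the ideal of that point. So for large $t$, the bundle $V_t$ is generically generated by copies of them.

Hence on a general curve of type $(a,b)$, the bundle $\T_Y$ is semistable and $\mu_{\min}(V_a\oplus V_b)>-ab/2$. After shrinking $\operatorname{Spec}R$, the same holds on the generic curve $G$ of this type in $Y_0$.

The universal curve $U$ is the total space of $V_a\oplus V_b$ over $Y_0$. Let $E_i$ be the pull-back of $\T_{Y_0}$ to $U$, pulled back $i$ times by the absolute Frobenius. Suppose that $i\ge1$ is minimal with $E_i|_G$ unstable, and let $E'\subset E_i$ be the saturated subsheaf inducing its maximal destabilizing subbundle.

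As $\operatorname{Pic}U=\operatorname{Pic}Y_0$, all degrees on $G$ are multiples of $ab$. Since $E_i$ has rank three, $\mathcal Hom(E',E_i/E')|_G$ has $\mu_{\max}\le-ab/2$. It thus receives no nonzero map from $\T_U|_G$, which is an extension of $\T_{Y_0}|_G$ by $(V_a\oplus V_b)|_G$. So the canonical connection preserves $E'$. By Cartier descent $E_{i-1}|_G$ is unstable, a contradiction. Thus every $E_i|_G$ is semistable of degree zero, and it has at most three independent sections.

Finally, dualize a presentation of $\Omega^1_{Y_0}$ by sums of line bundles $\O(-t)$, and pull it back by Frobenius. The space $H^0(\O_C(t))$ is $H^0(\O_{Y_0}(t))$ modulo the equations of $C$. So $h^0(F^*(\T_{Y_0}|_C))$ is, up to a constant, the corank of a matrix of size $O(Q^3)$ whose entries have degree at most one in those equations. It exceeds its generic value for a proportion $O(Q^3/q)$ of the curves.
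\end{proof}

The following lemma is an infinitesimal relative of the probabilistic fundamental theorem of projective geometry in \cite{KLOS}.

\begin{lemma}\label{test}
There is a $\theta>0$ such that the following holds for large $d$. Let $B$ be $\FF[\varpi]/(\varpi^2)$ or $W_2(\FF)$, and choose a lift $\widetilde D$ to $B$ of every $D\in M$. Suppose that the proportion of adjacent pairs with nonzero gap is less than $\theta$. Then $B\ne W_2(\FF)$, and at least half of the lifts are trivial.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $d\to\infty$ in which almost all gaps vanish.

\emph{Points.} Each $x\in Y_0(\FF)$ lies on $(1+o(1))q^{n-2}$ members of $M$, of which $O(q^{n-4})$ have a given tangent. Almost all pairs of these members are adjacent. For almost all $x$ we thus obtain a family of lines in affine $3$-space, almost all pairs of which meet, and in which any $O(q)$ directions are negligible.

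Choose three of these lines with independent directions, each meeting almost all the others. They are not pairwise skew, since they would then have at most $q$ common transversals. So two of them meet at a point $\tilde x$. Almost all lines meet both and are not coplanar with them, and these pass through $\tilde x$. Hence $\tilde x\in\widetilde D$ for almost all incident pairs $(x,D)$.

\emph{Surfaces.} Let $V=H^0(\O_{Y_0}(a))$, of dimension $h$, and let $V_B$ be the corresponding free $B$-module. As $H^1(\I_D(a))=0$, the equation $f\in V$ of $D$ has a lift vanishing on $\widetilde D$. Any $h$ points impose independent conditions in degree $b$. So choosing $D$ and $h$ rational points on it is, up to $o(1)$, the same as choosing $f$ and $h$ rational points on $Z(f)$, and then $D$ through them.

Almost always the first $h-1$ points are linearly independent, so their lifts determine the lift of $f$ up to a unit. Hence almost every $f\in V$ has a lift $\tilde f\in V_B$ vanishing at $\tilde x$ for almost all $x\in Z(f)(\FF)$.

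For almost all $(f,f')$, the lifts of $f$, $f'$ and $f+f'$ therefore vanish at the lifts of $h-2$ independent points of the curve $Z(f,f')$. This gives
\begin{equation}\label{pencil}
\widetilde{f+f'}\in B\tilde f+B\tilde f'.
\end{equation}

\emph{Additivity.} Fix $f_0\in V$ such that \eqref{pencil} holds for $(f_0,f)$ for almost all $f$. Rescale $\tilde f$ to the lift $\psi(f)$ for which $\widetilde{f_0+f}$ is proportional to $\tilde f_0+\psi(f)$. Apply \eqref{pencil} to $(f_0+f,f')$ and to $(f_0+f',f)$. It shows that the lift of $f_0+f+f'$ is almost always proportional to $\tilde f_0+\psi(f)+\psi(f')$. It is also proportional to $\tilde f_0+\psi(f+f')$. With \eqref{pencil} for $(f,f')$, this gives $\psi(f+f')=\psi(f)+\psi(f')$ for almost all pairs.

A map of finite abelian groups that is additive on almost all pairs agrees almost everywhere with a homomorphism \cite{BLR}. So $V_B\to V$ has an additive section $\Psi$ that agrees with $\psi$ almost everywhere. This excludes $B=W_2(\FF)$, where $p$ kills no lift of a nonzero vector.

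\emph{Linearity.} Write $\Psi(f)=f+\varpi Tf$. For almost all $x$, we have $\Psi(f)(\tilde x)=0$ for almost all $f$ vanishing at $x$, hence for all such $f$ by additivity. For these $x$, the value $(Tf)(x)$ is $\FF$-linear on $\{f:f(x)=0\}$.

It follows that, for $\lambda\in\FF$, the additive map $f\mapsto T(\lambda f)-\lambda Tf$ sends almost every $f$ to a multiple of $f$. So it is a scalar $\delta(\lambda)$. Now $\delta$ is a derivation of the finite field $\FF$, hence zero.

Thus $T$ is linear and defines a vector field on $\PP^{h-1}$, whose value at almost every $x$ is $\tilde x$. Its normal component along $Y_0$ has bounded degree and vanishes at almost all rational points, so it is zero. As $H^0(\T_{Y_0})=0$, almost all $\tilde x$ are trivial. For almost all $D$, the section of $\N_D$ defining $\widetilde D$ then vanishes at almost all rational points, and so is zero. This contradicts our assumption.
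\end{proof}

\section{The choice of contacts}\label{sec:contacts}

Let $C\in M_1$, let $F$ have degree $Q$ with $p\le Q\le d$, and assume $h^0(E)\le3$. Conditions (A2)--(A4) involve $X$ only through the points $x$ and the directions $e_x$. In this section a contact is such a pair $(x,e)$, defined over $\FF$. There are about $q^3$ of them. We write $\omega=\omega_{C'}$.

\begin{prop}\label{contacts}
There is an $r_0$, depending only on the genus of $C$, with the following property. Fix $r\ge r_0$ and an arbitrary contact $x_0$. Choose contacts $x_1,\dots,x_r$ successively, each outside a certain set of $O(Qq^2)$ contacts that depends on the earlier ones. Then:
\begin{itemize}
\item[(i)] the map $a:H^0(\K)\to k^{r+1}$ is bijective;
\item[(ii)] there is a homogeneous polynomial $\Pi$ of degree $O(Q)$ on $\Phi$ such that $\Pi(\varphi)\ne0$ implies (A3) and (A4), and $\Pi(\nabla\sigma)\ne0$ for some $\sigma\in H^0(\K)$ with $a_{x_0}(\sigma)=0$;
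\item[(iii)] for each contact $x$, the coefficients $(t_x,w_x)$ of $\nabla\sigma$ take all values as $\sigma$ ranges over the sections with $a_{x_0}(\sigma)=a_x(\sigma)=0$.
\end{itemize}
\end{prop}

\begin{proof}
All bundles on $C'$ below embed in sums of line bundles of degree $O(Q)$, so their nonzero sections have $O(Q)$ zeros. We will only exclude such zeros as points $x$, and lines or conics of directions $e$ at the other points. This removes $O(Qq^2)$ contacts at each step. The cohomology groups we have to kill have bounded dimension, because $h^0(E)\le3$ and $\deg E=0$.

\emph{Step 1.} Fix an effective divisor $G$ of degree $g(C)+6$. If $H^1(E^+(-G))\ne0$, choose a nonzero element $\eta$ of its Serre dual.A new contact with $\eta(x)(e)\ne0$ lowers the dimension. So after boundedly many contacts this group vanishes, and it stays zero. Then $H^1(E^+(-Z))=0$ for every effective $Z$ of degree at most six. Sections of $E^+$ therefore have arbitrary jets of order two at any two points.

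This proves (iii). It also shows that for a general $\sigma\in H^0(E^+)$ with $a_{x_0}(\sigma)=0$, the form $\varphi=\nabla\sigma$ satisfies (A3) and $\varphi\wedge\nabla\varphi\ne0$. We fix one such form $\varphi_1$. Steps 2 and 3 are carried out simultaneously on the remaining contacts.

\emph{Step 2.} Let $\K'\subset\K$ be the kernel of all the $a_x$. Then $\chi(\K')=\chi(E)-\chi(\T_C)=0$, so (i) says that $H^0(\K')=0$. We show that a new contact lowers $h^0(\K')$ if it is positive, and keeps it zero otherwise.

Let $0\neq\sigma\in H^0(\K')$. Its image in $F^*\N_C(P)$ is nonzero. Otherwise $\sigma$ would be a section of $F_*F^*\T_C/\T_C$. Taking $p$-th roots as often as possible and differentiating would give a nonzero section of a line bundle of degree $(2g(C)-2)(1-p^i)<0$. So we may require $a_x(\sigma)\ne0$.

A nonzero functional on $H^1(\K')$ is given by a nonzero section $\eta$ of $E^\vee\*\omega(P)$. If $\eta(x)(e)\ne0$, no section acquires the new pole $e/u$. Thus $h^0(\K')$ drops by one.

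Now let $H^0(\K')=H^1(\K')=0$. There is a unique section $\sigma_{x,e}$ of $\K'$ with the additional pole $e/u$ at $x$. Its image in $F^*\N_C$ is $\bar e/u+R_x(e)+O(u)$, with $R_x$ linear. The group $H^0(\K')$ stays zero if $\bar e\wedge R_x(e)\ne0$. We must show that this quadratic form in $e$ vanishes identically for only $O(Q)$ points $x$.

Choose a reduced divisor $Z$ of bounded degree, disjoint from $P$, with $H^1(E(Z))=H^0(E(-Z))=0$. By the K\"unneth formula, $E(Z)\boxtimes(E^\vee\*\omega(Z))$ has a section $K$ with a simple pole of residue the identity along the diagonal. Then
\begin{equation}\label{kernel}
\sigma_{x,e}=K(\cdot,x)e-\sum_\iota b_\iota(x,e)\,\sigma_\iota .
\end{equation}
Here the $b_\iota$ are the polar coefficients of $K(\cdot,x)e$ along $Z$ and its values under $a$. The $\sigma_\iota$ are the dual sections of $F_*E^+(Z)/\T_C$, and do not depend on $x$. So, as a function of $x$, the quadratic form has a polar divisor of bounded degree. It suffices to show that it is not always zero.

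Let $x$ approach $x_0$. Use the coordinates of Section \ref{sec:crit} at $x_0$, and let $u(x)=\zeta$. Then $K(u,\zeta)e$ is $e/(u-\zeta)$ plus a regular term.

For $e=\partial_2$, all $b_\iota$ are regular at $\zeta=0$. There \eqref{kernel} is a section of $\K'$, hence zero. So the coefficient of $\partial_2/u$ in the sum tends to $1$, and $R_x(\partial_2)=-\partial_2/\zeta+O(1)$.

For $e=\partial_3$, the only singular $b_\iota$ is the value of $a_{x_0}$, which is $-1/\zeta+O(1)$. So the third entry of $R_x(\partial_3)$ is $1/\zeta+O(1)$.

As $p\ne2$, the map $R_x$ is not a scalar multiple of $e\mapsto\bar e$. Hence the quadratic form is nonzero, which proves (i).

\emph{Step 3.} Let $E'\subset E^+$ be generated at each contact by $e_x/u$ and $uE$. Any $\varphi\in\Phi$ maps $\T_{C'}(-P)$ to $E'$. If all $t_x\ne0$, a section $\eta$ as in (A4) satisfies $\eta(e_x)=O(u)$, and so lies in $E'^\vee\*\omega$. Thus (A4) follows from (A3) and the injectivity of
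\begin{equation}\label{inj}
\varphi:H^0(E'^\vee\*\omega)\longrightarrow H^0(\omega^2(P)).
\end{equation}

Take $\varphi=\varphi_1$, and choose new directions $e$ independent of $\varphi_1(x)$. Then $N=E'/\varphi_1\T_{C'}(-P)$ is a bundle of rank two with determinant $\omega$, and the kernel of \eqref{inj} is $H^0(N)$. A new contact replaces $N$ by the bundle generated near $x$ by $\bar e/u$ and $uN$, where $\bar e$ is now the image in $N$ of the constant section $e$.

If $0\ne s\in H^0(N)$, we require $s(x)\wedge\bar e\ne0$. By the residue theorem no section acquires a pole, so $h^0(N)$ drops by one.

If $H^0(N)=0$, there is a unique section of $N(x)$ of the form $\bar e/u+R(e)+O(u)$, with $R$ linear. We need $\bar e\wedge R(e)\ne0$. If this quadratic form were zero, $R$ would kill $\varphi_1(x)$. But for $e=\varphi_1(x)$ the section $\bar e/u$ is regular, with value $-\nabla\varphi_1(x)$. The unique section is then zero, and $R(e)$ is the class of $\nabla\varphi_1(x)$. This is nonzero outside the zeros of $\varphi_1\wedge\nabla\varphi_1$.

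So after boundedly many contacts, \eqref{inj} is injective for $\varphi_1$, and it remains so. Let $\Pi$ be the product of a maximal minor of \eqref{inj} that is nonzero at $\varphi_1$ and the resultant of the two components of $\varphi$ in $F^*(\O_C(a)\oplus\O_C(b))\*\omega(2P)$. Its degree is $O(Q)$. Neither factor vanishes on all $\nabla\sigma$ with $a_{x_0}(\sigma)=0$, which gives (ii).
\end{proof}

\section{Construction of isostatic curves}\label{sec:iso}

Let $\Gamma\subset Y_0$ be a smooth curve of degree $O(d)$ with a bounded number of components. Assume that each component is geometrically connected and lifts to $W_2(\FF)$.

We first choose sets $\L_i\subset M_i$, called \emph{libraries}, to which further curves will be pinned. A \emph{bar} is a curve in $M_i$ that meets at least $n$ members of $\L_i$, where $n$ is the dimension of $M_i$. A bar is \emph{clean} if it meets exactly $n$ members of $\L_1\cup\L_2$ and misses $\Gamma$. A curve is \emph{light} if it meets at most $q^{1/2}$ bars.

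\begin{lemma}\label{library}
There are libraries with at most $d^{\varepsilon/4}$ members each, such that:
\begin{itemize}
\item[(a)] all their members are disjoint from each other and from $\Gamma$;
\item[(b)] there are $O^*(q)$ bars, and all but $O^*(q^{1/2})$ of them are clean and light;
\item[(c)] every $D\in M_i$ is adjacent to $n^2$ disjoint bars in $M_i$, any $n$ of whose forms on $D$ are independent. Each of these bars is adjacent to $n$ members of $\L_i$, and any $n$ of the $n+1$ forms on it given by these members and by $D$ are independent.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\L_i$ consist of $n^2\lceil\log^2q\rceil$ batches of $m_0=\lceil q^{1/n}\rceil$ curves, chosen uniformly and independently. Its size $m$ is at most $d^{\varepsilon/4}$, and $m^n=O^*(q)$. By Lemma \ref{count}(c), assertion (a) holds with probability $1-o(1)$.

By Lemma \ref{count}(d), a given curve is a bar with probability $O((m/q)^n)$. Two distinct curves in $M_i$ are both bars with probability $O((m/q)^{2n})$, since a library curve meets both with probability $O(q^{-2})$. For curves of different types the two events are independent. Hence the expected number of bars is $O^*(q)$, that of pairs of bars that meet is $O^*(q)$, and that of bars that are not clean is $O^*(1)$. Markov's inequality gives (b) with probability $1-o(1)$.

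For (c), fix $D$ and suppose that fewer than $n^2$ of its bars have been found in earlier batches. By Lemma \ref{count}, almost all $G\in M(\{D\})$ are disjoint from those bars and have a form on $D$ in general position with respect to theirs. For such a $G$, a proportion $(1+o(1))q^{-n}$ of the $n$-tuples of curves are adjacent to $G$ with forms as in (c).

Let $Z$ count the pairs formed by such a $G$ and such an $n$-tuple from the next batch. Then $\mathbb EZ=1+o(1)$. The estimates above give
\[ \mathbb EZ^2=O\big(q^{2n-2}(m_0/q)^{2n}+q^{n-1}(m_0/q)^n\big)=O(1). \]
So each batch supplies a further bar with probability bounded away from zero. Thus (c) fails for $D$ with probability $o(q^{-n})$, and we sum over $D$.
\end{proof}

Fix such libraries, and for each $D$ an ordered list of bars as in (c), called \emph{its} bars. A \emph{frame} is a nodal curve with at most $d^2$ components that consists of $\Gamma$, the libraries, and light members of $M_1\cup M_2$. Given a frame, a bar is \emph{blocked} if it is not clean, or is not light, or meets a component other than $\Gamma$ and the library curves. There are $O^*(q^{1/2})$ blocked bars.

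Let $\C$ be a set of at most two disjoint components of the frame that are not bars. Call $D\in M(\C)$ \emph{free} if it is light, is not a bar, and meets no blocked bar and no component outside $\C$. By Lemma \ref{count}(c), a random $D$ meets $O^*(1)$ bars on average. It meets a blocked bar or another component with probability $O^*(q^{-1/2})$. Thus \emph{almost all $D\in M(\C)$ are free}.

The bars of a free $D$ are not blocked, so each is pinned to the frame at $n$ smooth points of the library. At most two of them pass through the points where $D$ meets $\C$. The forms of $\C$ on $D$ are independent, and we complete them to a basis by $n-\#\C$ of the other bars. When $\C$ is empty we use the first $n$ bars. To \emph{attach} $D$ to $\C$ is to add these bars and then $D$. This adds $n+1-\#\C$ components, each pinned to the preceding ones.

\begin{prop}\label{build}
Let $Q_1,\dots,Q_s$ be powers of $p$ between $p$ and $d$, where $2\le s=O(p)$. Let $r_1,\dots,r_s\ge r_0$ be bounded. There is a constant $c$, depending only on the two types, such that the following holds for large $d$ whenever
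\[ c\big(d^{\varepsilon/2}+h^0(\N_\Gamma)\big)\le N_1,N_2\le d. \]
There are a map $f_0$ and a lift satisfying (A1)--(A5), where $X$ consists of $\Gamma$, of $N_1$ members of $M_1$ and of $N_2$ members of $M_2$. The curve $C$ consists of $C_1,\dots,C_s\in M_1$. On $C_l$ the map $F$ has degree $Q_l$, and there are $r_l+1$ contacts.
\end{prop}

\begin{proof}
We enlarge the frame step by step, starting with $X_1=\L_1$ and $X_2=\L_2\cup\Gamma$. Only members of $M_i$ are attached to $X_i$, so the two parts stay disjoint.

\emph{Step 1: removing motions.} Suppose that $\rho_{X_i}$ is surjective, as it is initially, and that $X_i$ has a motion $\mu\ne0$. Every free $D\in M_i$ receives, through its first $n$ bars, a section $\mu(D)$ of $\N_D$. Put $\mu(D)=0$ for the other curves, and apply Lemma \ref{test}.

Suppose that a proportion at least $\theta$ of the adjacent pairs have nonzero gap. We can then choose such a pair $(D,D')$ with $D$ free, and with $D'\in M_i(\{D\})$ free after $D$ has been attached. Attach $D$, and add $D'$ with its first $n$ bars.

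Otherwise $\mu(D')=0$ for at least half of all $D'$. The motion $\mu$ is nonzero on some component $G$ of the library or of $\Gamma$, since the later components are pinned. Attach a random $D$ to $\{G\}$, and choose $D'\in M_i(\{D\})$ at random. By Lemma \ref{count}(b) and (e), the following all hold with positive probability: both curves are free, $\mu$ extends to a nonzero section on $D$, the form of $D'$ does not kill it, and $\mu(D')=0$. Add $D'$ with its first $n$ bars.

In both cases we have added pinned curves and one further node $D\cap D'$, at which $\mu$ has nonzero gap. So $\rho_{X_i}$ stays surjective and its kernel drops by one. After adding $O(d^{\varepsilon/4}+h^0(\N_\Gamma))$ components, $X_1$ and $X_2$ are isostatic.

\emph{Step 2: roots.} Each bar of $X_i$ carries $n+1$ nodes, with forms in general position. Hence each $s^z$ is nonzero on some component that is not a bar. Let $G_1,G_2,\dots$ be these components. Attach a curve $D_1$ to $\{G_1\}$, a curve $D_2$ to $\{D_1,G_2\}$, a curve $D_3$ to $\{D_2,G_3\}$, and so on. We call this \emph{joining} the $G_l$, and we call the last curve the \emph{root}.

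Suppose that at most $q^{1/2}$ collections of normal vector fields are given. By Lemma \ref{count}(b), we can choose $D_l$ so that each collection that is nonzero on $D_{l-1}$ or on $G_l$ has nonzero extension to $D_l$. For a node $z$ created with $D_l$, the field $s^z$ vanishes on the earlier curve, so it is nonzero on $D_l$. Thus after joining, $X_i$ is connected and every $s^z$ is nonzero on the root.

We may prolong the process by attaching a curve to the root, or to the root and a library curve disjoint from it. This adds $n$ or $n-1$ components. These numbers are coprime, so the size of $X_i$ can be increased by any large number. Steps 3 and 4 add numbers of components that are known in advance and are $O(p\log q)$. We can therefore arrange that the final totals are $N_1$ and $N_2$.

\emph{Step 3: the curves $C_l$.} Put $i(1)=1$, and $i(l)=2$ for $l>1$. For each $l$, attach a random curve $R_l$ to the root of $X_{i(l)}$, and choose a random $C_l\in M_1(\{R_l\})$. By Lemmas \ref{count} and \ref{strong} we may assume:
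\begin{itemize}
\item both curves are free, and $h^0(E)\le3$ on $C'_l$;
\item the fields $s^z$ of Step 2 on $X_{i(l)}$, and those of the nodes created with $R_l$, are nonzero at the point $x_{l,0}=R_l\cap C_l$.
\end{itemize}
We include $R_l$ and its bars in $X_{i(l)}$, and we add $C_l$ to the frame. From now on $X_1$ and $X_2$ are fixed.

\emph{Step 4: adjustable contacts.} The other $r_l$ contacts of $C_l$ will lie on curves attached to $X_i$, where $i\ne i(l)$. We construct them one at a time.

The lift of $X_i$ to $W_2$ induces a lift of each free $D$ through its first $n$ bars. Lift the other members of $M_i$ arbitrarily. By Lemma \ref{test}, we find a pair $(D,D')$ as in the first case of Step 1 whose lifts have nonzero gap. We may assume that the form of $D'$ on $D$ kills no member of the basis dual to the forms of the first $n$ bars of $D$.

Add $D$, $D'$ and their first $n$ bars to the frame. They form a \emph{switch} with two positions:
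\begin{itemize}
\item[(0)] keep only $D'$ and its $n$ bars;
\item[(1)] keep $D$ and its $n$ bars, and pin $D'$ by $D$ and $n-1$ of its bars.
\end{itemize}
Together with $X_i$, either position gives an isostatic curve. The two positions induce different lifts of $D'$ to $W_2$. In either position, $s^z$ is nonzero on $D'$ for every new node $z$.

Build $K$ switches, where $K$ is even and $q^{1/10}\le2^K\le4q^{1/10}$, and join their curves $D'$. A \emph{setting} $\xi$ is a choice of positions with exactly $K/2$ switches in position (1). There are at least $q^{1/11}$ settings, and all use the same number of components.

While joining, keep track of $s^z$ for every setting and every new node $z$. Keep track also of the difference between the lifts to $W_2$ for every pair of distinct settings. These are fewer than $q^{1/2}$ collections of normal vector fields. All vanish on $X_i$, and we arrange that all are nonzero on the new root $G$.

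Now choose a free $D\in M_i(\{G,C_l\})$. By Lemma \ref{count}(b), we may assume that its contact $x$ with $C_l$ avoids the set excluded by Proposition \ref{contacts}. Complete the forms of $G$ and $C_l$ on $D$ to a basis by $n-2$ bars of $D$. Each of the $n$ coordinate hyperplanes contains the forms of at most $n-1$ of its $n^2$ bars. So one more bar gives $n+1$ forms, any $n$ of which are independent.

Pin $D$ by $G$ and these $n-1$ bars. Each tracked collection, and $s^z$ for each node just created, restricts on $D$ to a nonzero section killed by all but one of the $n$ pinning forms. Hence the form of $C_l$ does not kill it.

We call the resulting configuration the \emph{arm} of $x$. It has two properties:
\begin{itemize}
\item[($*$)] for distinct settings, the difference $\delta_x$ of the lifts is nonzero;
\item[($**$)] for each node $z$ of the arm, $s^z$ is supported on the arm and $s^z(x)\ne0$.
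\end{itemize}

\emph{Step 5: choosing the settings.} A setting of every arm determines a curve $X$, formed by $X_1$, $X_2$ and the arms. The curve $X\cup C$ is connected, and (A1) and (A2) hold. By Hensel's lemma, $\widehat X$ is the union of $\widehat X_1$, $\widehat X_2$ and lifts of the pinned complete intersections in the arms. So $c_z=0$ for the nodes of the arms, and the other $c_z$ do not depend on the settings.

Fix reference settings, and let $\varphi^0$ be the form given by Theorem \ref{criterion}. For other settings, Lemma \ref{compare} gives $\varphi=\varphi^0+\nabla\sigma$ with $a(\sigma)=(\delta_x)$. By Proposition \ref{contacts}(i), the restriction of $\varphi$ to $C'_l$ is an affine function of the $\delta_x$ at the contacts of $C_l$.

Choose the settings independently and uniformly at random. Then $\delta_{x_{l,0}}=0$. By ($*$), the other $\delta_x$ are independent, and each is uniform on a set of at least $q^{1/11}$ elements. A nonzero polynomial of degree $O(d)$ in these variables therefore vanishes with probability $O(dq^{-1/11})$. It remains to express each failure of (A3)--(A5) in this way.

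For (A3) and (A4) on $C'_l$, the polynomial $\Pi(\varphi^0+\nabla\sigma)$ has nonzero leading part by Proposition \ref{contacts}(ii).

For (A5) at a node of the arm of $x$, condition on the setting of that arm. By ($**$), the sum in (A5) is $t_x$ times a fixed nonzero linear form in $w_x$. By Proposition \ref{contacts}(iii), this is a nonconstant quadratic polynomial in the remaining variables.

For (A5) at a node $z$ of $X_i$, condition on the settings of all arms attached to $X_i$. This fixes $s^z$, and it fixes $\varphi$ on the curves $C'_l$ with $i(l)\ne i$. The terms that still vary are those at the contacts $x_{l,0}$ with $i(l)=i$. They involve disjoint sets of variables. By Step 3 and Proposition \ref{contacts}(iii), at least one of them is nonconstant.

There are $O^*(1)$ conditions in all. So they hold simultaneously with probability $1-O^*(q^{-1/11})>0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

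We need curves whose genus is much larger than both their degree and their number of moduli.

\begin{lemma}\label{det}
Let $\ell\ge1$ with $\ell^2=O(d)$. There is a smooth, geometrically connected curve $\Delta\subset Y_0$ that is disjoint from the correction curves, lifts to $W_2(\FF)$, and satisfies
\[ [\Delta]=\tfrac12\ell(\ell+1)L^2,\qquad g(\Delta)=1+\tfrac16\ell(\ell+1)(2\ell+1)L^3,\qquad h^0(\N_\Delta)=O(\ell^2). \]
\end{lemma}

\begin{proof}
Let $\Delta$ be the degeneracy locus of an $\ell\times(\ell+1)$ matrix of sections of $L$. The matrix has arbitrary first jet at any point. So passing through a given point is two conditions, and failing to be a smooth curve there is four. These conditions are given by equations of degree $O(\ell)$. The unsuitable matrices thus lie in a proper subvariety of degree $O(\ell^4)=O^*(1)$, and a suitable one exists over $\FF$. Lifting the matrix lifts $\Delta$.

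The resolution
\[ 0\to\O(-\ell-1)^{\ell}\to\O(-\ell)^{\ell+1}\to\I_\Delta\to0 \]
gives the class and the genus. It also shows that $H^1(\I_\Delta(t))=0$ for all $t$, so $\Delta$ is connected. Finally, $H^0(\N_\Delta)$ embeds in $\operatorname{Ext}^1(\I_\Delta,\I_\Delta)$, which is a quotient of $H^0(\I_\Delta(\ell+1))^\ell$. The last space has dimension at most $\ell(\ell+1)h^0(L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to find a $\kappa$ depending on $Y$, $H$ and $\varepsilon$. Indeed, the value for $\varepsilon=1/2$ then serves for all $\varepsilon$, since for large $d$ the genera up to $d^{1/2}$ are covered whatever the constant.

Write $\gamma=\beta+jH^2$. Put $T=\lfloor c_0\min(g,d)\rfloor$, with $c_0>0$ so small that $T(\wt_1+\wt_2)\le g/2$ and $T(j_1+j_2)\le j/2$. Choose $\ell$ maximal with $g(\Delta)\le g-T(\wt_1+\wt_2)$, and take $\Delta$ as in Lemma \ref{det}. Then $\ell^2=O(g^{2/3})$. So $\ell^2/T$ is as small as we wish, once $\kappa$ is small and $d$ is large.

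Choose a multiple $y$ of $p$ with $yj_1=j-T(j_1+j_2)+O(p)$. Expanding $y-p$ in base $p$, write $y=Q_1+\dots+Q_s$ as a sum of positive powers of $p$. The number of digits is bounded, so $2\le s=O(p)$.

Let $\Gamma$ be the union of $\Delta$ and a correction curve, and write $[\Gamma]=\beta+j_\Gamma H^2$. Let $g_1$ be the genus of the members of $M_1$. By \eqref{genus}, the map $f_0$ of Proposition \ref{build} has class $\gamma$ and genus $g$ if
\begin{align*}
N_1j_1+N_2j_2&=j-j_\Gamma-yj_1,\\
N_1\wt_1+N_2\wt_2&=g-1-\wt(\Gamma)-\sum_{l=1}^s(g_1+r_l).
\end{align*}

Choose the correction curve so that the first right-hand side is divisible by $I$. Then take $r_l=r_0$ for $l>1$, and choose $r_1$ with $r_0\le r_1<r_0+I$ so that the second right-hand side is divisible by $I$. The system now has an integral solution, and
\[ N_i=T+O(\ell^2+p). \]
For small $\kappa$ and large $d$, these numbers satisfy the hypothesis of Proposition \ref{build}. The class $\beta$ contributes only to terms of size $O(p)$, so $\kappa$ does not depend on it.

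Theorem \ref{criterion} gives a smooth, geometrically connected, isolated curve of genus $g$ over a finite extension of $\operatorname{Frac}W$. This field embeds in $\CC$ compatibly with $R\subset\CC$, so we obtain such a curve on $Y$. Specialization is compatible with cycle classes in \'etale cohomology at every prime other than $p$. For large $d$, the group $H_2(Y,\ZZ)$ has no $p$-torsion. Hence the curve has class $\gamma$.
\end{proof}

We finish by showing that the exponent $3/2$ cannot be raised. The argument uses a hypersurface containing the curve, as in \cite[Lemma 2.5]{yu2}.

\begin{prop}\label{upper}
There is a constant $\kappa'$, depending only on $(Y,H)$, such that every smooth, connected, isolated curve $C\subset Y$ of degree $d$ has genus $g\le\kappa'd^{3/2}$.
\end{prop}

\begin{proof}
We have $h^0(\O_C(s))\le sL\cdot C+1$, while $h^0(\O_Y(s))$ grows like $s^3$. So $C$ lies on a member of $|sL|$ with $s=O(\sqrt d)$. Its multiplicity along $C$ is at most $sL^3$.

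Homogeneous vector fields of some fixed degree span the tangent spaces of the punctured affine cone over $Y$. Differentiating along a suitable one lowers the multiplicity by one and raises the degree by a constant. We thus obtain a section of $\O_Y(t)$, with $t=O(\sqrt d)$, vanishing to order exactly one along $C$.

This section gives a nonzero map $\N_C\to\O_C(t)$. As $h^1(\N_C)=h^0(\N_C)=0$, we get $H^1(\O_C(t))=0$. Hence $g-1\le tL\cdot C=O(d^{3/2})$.
\end{proof}

\end{document}
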